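\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cons}[thm]{Construction}
\newtheorem*{sassu}{Standing Assumptions}

\renewcommand{\bar}[1]{\overline{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}

\title[Cell-like equivalence of boundaries of CAT(0) groups]{On the cell-like equivalence and non-uniqueness of boundaries of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a torsion-free $\CAT(0)$ group with continuum many boundaries, no two of which are cell-like equivalent. This gives a negative answer to a question of Bestvina. The same method produces a right-angled Coxeter group with continuum many pairwise non-homeomorphic boundaries.
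\end{abstract}

\subjclass[2020]{20F67, 20F65, 20F55, 57N60}
\maketitle

\section{Introduction}

A \emph{$\CAT(0)$ group} is a group $G$ that acts geometrically (properly, cocompactly and by isometries) on a proper $\CAT(0)$ space $X$. The visual boundary $\partial X$ is then called \emph{a boundary} of $G$. Right-angled Coxeter groups, acting on their Davis complexes, are basic examples, and boundaries are one of the main tools for telling such groups apart. For instance, Haulmark--Nguyen--Tran \cite{HNT} distinguish relatively hyperbolic right-angled Coxeter groups up to quasi-isometry by their Bowditch boundaries, which are quotients of the boundaries of the Davis complexes \cite{Tran}. The $\CAT(0)$ boundary itself cannot be used directly, because it may depend on $X$. It does not if $G$ is hyperbolic or has isolated flats \cite{HK}. However, Croke--Kleiner \cite{CK} found a group with two non-homeomorphic boundaries, and Wilson \cite{Wilson} showed that their group has uncountably many.

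In this paper, we ask how far apart the boundaries of one group can be. We show that the main proposed substitute for uniqueness is false, and that uniqueness itself fails among right-angled Coxeter groups.

\subsection{Cell-like equivalence}

All boundaries of a $\CAT(0)$ group have the same shape \cite{Bes96,Ontaneda}. A surjective map between compact metric spaces is \emph{cell-like} if each point preimage has the shape of a point. Two compact metric spaces $Z$ and $Z'$ are \emph{cell-like equivalent} if they are joined by a finite chain
\[
Z\longleftarrow Z_1\longrightarrow Z_2\longleftarrow\cdots\longrightarrow Z'
\]
of cell-like maps. Bestvina asked whether all boundaries of a $\CAT(0)$ group are cell-like equivalent (see \cite{Bes96,BesQ} and the discussion in \cite{GM12}). Guilbault--Mooney \cite{GM12,GM14} developed a general strategy for this question. They obtained a positive answer, with equivariant maps, for the admissible groups of Croke and Kleiner. As far as we know, both the question and its equivariant form have remained open. Our main result answers both.

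\begin{thm}
\label{main}
There are a torsion-free group $G$ and a family $(U_\theta)_{\theta\in I}$ of proper $\CAT(0)$ spaces, indexed by an open interval $I$, such that:
\begin{enumerate}
\item $G$ acts geometrically on each $U_\theta$;
\item if $\theta\neq\theta'$, then $\partial U_\theta$ and $\partial U_{\theta'}$ are not cell-like equivalent.
\end{enumerate}
\end{thm}

No equivariance is assumed in (2). The proof even rules out chains of compact Hausdorff spaces and surjections whose point preimages are acyclic in integral \v{C}ech cohomology.

The underlying phenomenon was discovered by Ferry \cite{Ferry}: a circle together with a ray that spirals onto it has the shape of a circle, but is not cell-like equivalent to a circle. Daverman--Venema \cite{DV} gave locally connected examples. To bring such spirals into the boundary of a group we proceed in three steps.

First, we construct a finite $2$--complex with a family of non-positively curved metrics and a flat plane on which a change of metric acts like a logarithmic spiral. Thus the Cayley graph of its fundamental group $K$ contains a ray which stays in a sector for one metric and winds infinitely often for another. Second, we attach high-dimensional cells to the Cayley graph so that the labelled graph can be read off from cup products. This prevents a cell-like equivalence from exchanging our ray for a different one. Third, we use a $\CAT(0)$ version of the reflection group trick of Davis \cite{Davis83,Davis} to make these cup products appear in the boundary of a group $W\rtimes K$, where $W$ is an infinitely generated right-angled Coxeter group.

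\subsection{Right-angled Coxeter groups}

Croke and Kleiner change the boundary by changing the angles in a flat. Qing \cite{Qing} showed that right-angled Coxeter groups acting on their spaces do not allow this. It has been asked whether every Coxeter group has a unique boundary (see \cite{Hosaka,Qing}). It is known that the equivariant quasi-isometry between two $\CAT(0)$ spaces need not extend to their boundaries. Bowers--Ruane \cite{BR} showed this for a product of a tree and a line, and Yamagata \cite{Yamagata} gave a Coxeter example. The last two steps above turn such a failure of extension into a difference of homeomorphism type.

\begin{thm}
\label{racg}
There is a finitely generated right-angled Coxeter group with continuum many pairwise non-homeomorphic boundaries.
\end{thm}

We do not know whether the boundaries in Theorem~\ref{racg} are cell-like equivalent. Also, all our examples have large dimension. This leaves the following problems.

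\begin{prob}
Decide whether all boundaries of a right-angled Coxeter group are cell-like equivalent.
\end{prob}

\begin{prob}
Find the least dimension of two boundaries of a $\CAT(0)$ group that are not cell-like equivalent.
\end{prob}

\subsection{Outline of the paper}

Section~\ref{prelim} collects background material. In Section~\ref{invariant}, we introduce an invariant of cell-like equivalence. In Section~\ref{extension}, we construct the groups $W\rtimes K$ and their $\CAT(0)$ spaces, and we compute the invariant for their boundaries. Section~\ref{examples} contains the examples. Theorem~\ref{main} is proved in Subsection~\ref{proofmain} and Theorem~\ref{racg} in Subsection~\ref{proofracg}.

\section{Preliminaries}
\label{prelim}

This section fixes notation and states the facts we need about $\CAT(0)$ spaces, Davis complexes and \v{C}ech cohomology.

\subsection{$\CAT(0)$ spaces and their boundaries}

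For a proper $\CAT(0)$ space $X$ we write $\bar X=X\cup\partial X$, with the cone topology.

\begin{thm}[II.11.1, II.4.1, II.5.6 and II.4.14 in \cite{BH}]
\label{bh}
\leavevmode
\begin{enumerate}
\item A space obtained by gluing two complete $\CAT(0)$ spaces along isometric closed convex subspaces is complete and $\CAT(0)$.
\item Let $P$ be a finite connected piecewise Euclidean $2$--complex in which every embedded cycle in every vertex link has length at least $2\pi$. Then the universal cover of $P$ is $\CAT(0)$, and each local isometric embedding $\R^2\to P$ lifts to an isometric embedding.
\end{enumerate}
\end{thm}

\begin{lem}
\label{dim}
If $X$ is a proper $\CAT(0)$ piecewise Euclidean $2$--complex, then $\dim\partial X\leq 1$.
\end{lem}

\begin{proof}
A metric sphere is closed and has empty interior in each $2$--cell, so it has dimension at most one. The boundary is an inverse limit of metric spheres.
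\end{proof}

\subsection{Right-angled Coxeter groups and their chambers}

Our reference is \cite{Davis}. We allow infinitely many generators.

\begin{defn}
Let $L$ be a countable, locally finite, finite-dimensional flag complex with vertex set $S$. The \emph{right-angled Coxeter group} with \emph{nerve} $L$ is
\[
W=\langle\, S\mid s^2=1 \text{ for } s\in S,\ st=ts \text{ for adjacent } s,t\,\rangle .
\]
Its \emph{Davis complex} $\Sigma$ is the $\CAT(0)$ cube complex with vertex set $W$ and one cube for each coset $w\langle\sigma\rangle$, where $\sigma$ is a simplex of $L$. Each hyperplane has a \emph{type} $s\in S$ and is the fixed set of a conjugate of $s$. Crossing hyperplanes have adjacent types.
\end{defn}

The \emph{chamber} $D$ is the set of points of $\Sigma$ that no hyperplane strictly separates from the vertex $1$. Let $D_s$ be the fixed set of $s$ in $D$, and put $D^T=\bigcup_{s\in T}D_s$ for $T\subset S$. The space $D^S$ is naturally homeomorphic to $L$, in such a way that $D_s$ is the closed star of $s$ in the barycentric subdivision.

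Write $w\preceq w'$ if every hyperplane that separates $1$ from $w$ separates $1$ from $w'$. Each element has finitely many predecessors. Hence we can fix an enumeration $w_0=1,w_1,w_2,\dots$ of $W$ such that $w_i\preceq w_j$ implies $i\leq j$. For $w\neq1$ the set $\sigma(w)=\{s\in S\mid ws\preceq w\}$ spans a non-empty simplex.

\begin{lem}[Davis \cite{Davis83}]
\label{shelling}
Let $k\geq1$, $w=w_k$ and $\sigma=\sigma(w)$. Then
\[
wD\cap\bigcup_{i<k}w_iD=wD^{\sigma}\qquad\text{and}\qquad wD\cap\bigcup_{i>k}w_iD=wD^{S-\sigma}.
\]
If $L$ is a PL $d$--manifold without boundary, then $D^\sigma$ is a $d$--ball with boundary sphere $D^\sigma\cap D^{S-\sigma}$.
\end{lem}

\begin{proof}
Let $y\in D$ and $\tau=\{s\mid y\in D_s\}$. The chambers containing $wy$ correspond to the elements of $w\langle\tau\rangle$. The element $w$ is the least of these if $\tau\cap\sigma=\emptyset$, and the greatest if $\tau\subset\sigma$. Moreover, $ws$ comes before $w$ if $s\in\sigma$ and after $w$ otherwise. This gives both formulas. The set $D^\sigma$ is a regular neighborhood of the simplex $\sigma$ in $L$, with frontier $D^\sigma\cap D^{S-\sigma}$. In a PL manifold it is therefore a ball \cite[Chapter 3]{RS}.
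\end{proof}

\subsection{Cohomology and acyclic maps}

All cohomology is \v{C}ech cohomology, with rational coefficients unless we say otherwise. For a locally compact Hausdorff space $Y$, the cohomology with compact supports $H_c^*(Y)$ is the reduced cohomology of the one-point compactification. A class is \emph{supported in} an open set $O\subset Y$ if it lies in the image of $H_c^*(O)\to H_c^*(Y)$. Classes supported in disjoint open sets have product zero.

We use the long exact sequence relating $H_c^*(O)$, $H_c^*(Y)$ and $H_c^*(Y-O)$, the vanishing of cohomology above the covering dimension, and the continuity of cohomology under inverse limits of compact spaces. We write $\TT=\R/\Z$. For a compact Hausdorff space $Z$, the homotopy classes of maps $Z\to\TT$ form the group $H^1(Z;\Z)$.

\begin{defn}
A proper surjection is \emph{$r$--acyclic} if the reduced integral cohomology of each point preimage vanishes in degrees at most $r$.
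\end{defn}

A cell-like map is $r$--acyclic for all $r$. Applying the Vietoris--Begle theorem to one-point compactifications gives the following.

\begin{thm}[Theorem 6.9.15 in \cite{Spanier}]
\label{vb}
An $r$--acyclic map between locally compact Hausdorff spaces induces isomorphisms on $H_c^q$ for $q\leq r$, with integral and with rational coefficients.
\end{thm}

\section{Cohomology rings of infinite cyclic covers}
\label{invariant}

The infinite cyclic cover defined by a map to the circle carries a height function. In this section, we show that a cell-like equivalence preserves the cohomology ring of this cover, and preserves the heights of all classes up to a uniform error. Fix an integer $r\geq3$.

\begin{defn}
Let $Z$ be a compact Hausdorff space and $\varphi\colon Z\to\TT$ a map. Put
\[
Z^\varphi=\{(z,t)\in Z\times\R\mid \varphi(z)=t \bmod 1\}
\qquad\text{and}\qquad
R(Z,\varphi)=\bigoplus_{q=3}^{r}H_c^q(Z^\varphi).
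\]
We regard $R(Z,\varphi)$ as a graded $\Q$--algebra without unit, in which products of degree greater than $r$ are zero. For $Y\subset Z$ we write $Y^\varphi$ for the preimage of $Y$ in $Z^\varphi$.

The coordinate $t$ is the \emph{height}. A class is \emph{supported over} an open set $J\subset\R$ if it is supported in the set of points with height in $J$. A homomorphism of graded algebras $R(Z',\varphi')\to R(Z,\varphi)$ is \emph{controlled} if there is $\kappa>0$ such that, for every $J$, it takes classes supported over $J$ to classes supported over the $\kappa$--neighborhood of $J$.
\end{defn}

\begin{lem}
\label{control}
Let $f\colon Z\to Z'$ be a map of compact Hausdorff spaces, and let $\varphi\colon Z\to\TT$ and $\varphi'\colon Z'\to\TT$ be maps with $\varphi$ homotopic to $\varphi'f$.
\begin{enumerate}
\item The map $f$ induces a controlled homomorphism $f^*\colon R(Z',\varphi')\to R(Z,\varphi)$.
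\item If $f$ is $r$--acyclic, then $f^*$ is an isomorphism with controlled inverse. In this case every map $Z\to\TT$ is homotopic to one that factors through $f$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a continuous function $u\colon Z\to\R$ with $\varphi=\varphi'f+u \bmod 1$, taking $u=0$ if $\varphi=\varphi'f$. Since $Z$ is compact, there is $\kappa$ with $|u|<\kappa$. The map $\tilde f(z,t)=(f(z),t-u(z))$ from $Z^\varphi$ to $(Z')^{\varphi'}$ is proper and changes heights by less than $\kappa$. This proves (1).

If $f$ is $r$--acyclic, then so is the restriction of $\tilde f$ to the preimage of any open set. By Theorem~\ref{vb}, $f^*$ is an isomorphism. Let $O\subset(Z')^{\varphi'}$ be the set of points with height in the $\kappa$--neighborhood of $J$. A class on $Z^\varphi$ supported over $J$ is supported in $\tilde f^{-1}(O)$, so it is the image of a class supported in $O$. Thus the inverse is controlled. The last statement holds because $f$ induces an isomorphism on $H^1(-;\Z)$.
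\end{proof}

Applying the lemma to each map of a chain, we obtain our invariant.

\begin{prop}
\label{ce}
If $Z$ and $Z'$ are cell-like equivalent, then for every $\varphi'\colon Z'\to\TT$ there are a map $\varphi\colon Z\to\TT$ and a controlled isomorphism $R(Z',\varphi')\to R(Z,\varphi)$. \qed
\end{prop}

\section{Boundaries of extensions of right-angled Coxeter groups}
\label{extension}

In this section, we enlarge a $\CAT(0)$ group $K$ to a group whose boundary remembers a given graph on which $K$ acts. Throughout the section we work with the following data.

\begin{sassu}
The group $K$, the space $X$ and the graph $\Gamma$ satisfy the following conditions:
\begin{enumerate}
\item $K$ acts geometrically on $X$, which is a proper $\CAT(0)$ piecewise Euclidean $2$--complex;
\item $K$ acts properly and cocompactly on the locally finite simplicial graph $\Gamma$, adjacent vertices lie in different orbits, and an equivariant map $j\colon\Gamma\to X$ is given;
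\item either (a) $K$ acts freely on $\Gamma$, or (b) $K$ is a right-angled Coxeter group and $\Gamma$ is the barycentric subdivision of the $1$--skeleton of its Davis complex.
\end{enumerate}
\end{sassu}

\subsection{Encoding a graph by cup products}

\begin{cons}
\label{consF}
Give each vertex $x$ of $\Gamma$ an even \emph{label} $m(x)\geq4$. We require that two vertices have the same label if and only if they lie in the same orbit, and that the largest label is less than twice the smallest. From now on $r$ is twice the largest label.

Attach to each vertex $x$ a sphere $S_x$ of dimension $m(x)$, with inclusion $\iota_x$. Attach to $S_x$ a cell of dimension $2m(x)$ along the Whitehead product $[\iota_x,\iota_x]$. For each edge $e$ with endpoints $x$ and $y$, attach to $S_x\cup e\cup S_y$ a cell of dimension $m(x)+m(y)$ along $[\iota_x,\iota_y]$. We do this equivariantly, letting the stabilizer of $x$ fix $S_x$ and its $2m(x)$--cell pointwise. Let $F$ be the resulting complex. It has dimension $r$.

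There is an equivariant retraction $F\to\Gamma$ that sends $S_x$ and its $2m(x)$--cell to $x$, and sends the open cell associated to $e$ into the open edge $e$. We use it to extend $j$ to $F$. Let $\bar F=F\cup\partial X$ be the compactification in which a sequence of points of $F$ converges to $\xi\in\partial X$ if and only if its image under $j$ does. Formally, $\bar F$ is the closure of the graph of $j$ in $F^+\times\bar X$, where $F^+$ is the one-point compactification.
\end{cons}

For a map $\psi\colon\bar F\to\TT$, the cover $F^\psi$ is built in the same way from the labelled graph $\Gamma^\psi$. For a vertex $x$ of $\Gamma$ or $\Gamma^\psi$, let $O_x$ be the preimage of the open star of $x$ in $F$ or $F^\psi$. This set is open and connected, and $O_x$ meets $O_y$ when $x$ and $y$ are adjacent.

\begin{lem}
\label{ringF}
For every $\psi\colon\bar F\to\TT$ there are classes $\alpha_x\in R(\bar F,\psi)$ of degree $m(x)$, indexed by the vertices $x$ of $\Gamma^\psi$, such that:
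\begin{enumerate}
\item for each label $m$, the classes $\alpha_x$ with $m(x)=m$ form a basis in degree $m$;
\item the squares $\alpha_x^2$ are linearly independent;
\item for $x\neq y$, we have $\alpha_x\alpha_y\neq0$ if and only if $x$ and $y$ are adjacent;
\item $\alpha_x$ is supported in $O_x$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{dim} and the long exact sequence, $H_c^q(F^\psi)\to H_c^q(\bar F^\psi)$ is an isomorphism for $q\geq3$. We compute $H_c^*(F^\psi)$ with finitely supported cellular cochains. All cells outside $\Gamma^\psi$ have even dimension at least four, so their duals form a basis in degrees at least three. Let $\alpha_x$ be the class dual to $S_x$. No label is a sum of two labels, which gives (1). The complement of $O_x$ is a subcomplex on which $\alpha_x$ vanishes, which gives (4).

The coefficient of a cell in a product can be computed in any subcomplex that contains the cell. The Whitehead square of an even-dimensional sphere has Hopf invariant $\pm2$, and the subcomplex formed by $S_x\cup e\cup S_y$ and the cell of $e$ is homotopy equivalent to $S_x\times S_y$ (see \cite[Sections 4.2 and 4.B]{Hatcher}). Hence $\alpha_x^2$ is $\pm2$ times the dual of the $2m(x)$--cell at $x$. For $x\neq y$, the product $\alpha_x\alpha_y$ is, up to sign, the dual of the cell of the edge joining $x$ to $y$, and it is zero if there is no such edge. This gives (2) and (3).
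\end{proof}

Next we replace $F$ by a manifold, which will be the nerve of our Coxeter group.

\begin{cons}
\label{consL}
Put $d=2r+3$. We first construct an orientable PL $(d+1)$--manifold $M$ with a proper cocompact action of $K$ and an equivariant homotopy equivalence $M\to F$.

In case (a), embed in $\R^{d+1}$ a finite $r$--dimensional simplicial complex homotopy equivalent to $F/K$. Let $M_0$ be a regular neighborhood, and let $M$ be the cover of $M_0$ that corresponds to $F$.

In case (b), let $F_0$ be the part of $F$ over the closed star of the vertex $1$ of $\Gamma$. For each generator $t$ of $K$, let $F_t\subset F_0$ be the part over the midpoint of the edge from $1$ to $t$. The sets $F_t$ are disjoint, and $F$ is obtained from $K\times F_0$ by identifying $(g,y)$ with $(gt,y)$ for $y\in F_t$. Replace $(F_0,\bigcup F_t)$ by a homotopy equivalent finite simplicial pair of dimension $r$, and embed it in a closed half-space of $\R^{d+1}$ so that it meets the bounding hyperplane exactly in the subcomplex. Let $M_0$ be a regular neighborhood that meets this hyperplane in disjoint regular neighborhoods $M_t$ of the sets $F_t$. Let $M$ be obtained from $K\times M_0$ by the same identifications along the sets $M_t$. Orienting each copy of $M_0$ according to the parity of $g$ shows that $M$ is orientable.

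In both cases put $L=\partial M$. Choose an invariant PL triangulation of $L$, in which $L_0=L\cap M_0$ is a subcomplex in case (b), and pass to its barycentric subdivision. Then $L$ is a flag complex. Each vertex $s$ is the barycenter of a simplex of some dimension $\delta(s)$, and $\delta(s)\neq\delta(s')$ when $s$ and $s'$ are adjacent.
\end{cons}

\begin{lem}
\label{LF}
The map $L\to F$ induces isomorphisms on $H_c^q$ for $q\leq r+1$, with integral and with rational coefficients. The same holds for its pullback to any covering space of $F$.
\end{lem}

\begin{proof}
Let $F'$ be a covering space of $F$, and let $M'$ and $L'$ be the induced covers. The map $M\to F$ is a proper homotopy equivalence, and hence so is $M'\to F'$. By Poincar\'e duality, $H_c^q(M'-L')\cong H_{d+1-q}(F')$, which vanishes for $q\leq r+3$. Now apply the long exact sequence.
\end{proof}

\subsection{A $\CAT(0)$ version of the reflection group trick}

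Let $W$ be the right-angled Coxeter group with nerve $L$. The action of $K$ on $L$ defines a semidirect product $W\rtimes K$, which acts on the Davis complex $\Sigma$ of $W$. This group is constructed from $K$ and $\Gamma$ alone, without reference to the metric of $X$.

\begin{cons}
\label{consU}
Choose an equivariant map $s\mapsto p_s$ from $S$ to $X$. Choose $\rho>0$ such that the distance from $p_s$ to $p_{s'}$ is at most $\rho$ whenever $s$ and $s'$ are adjacent. Let $A_s$ be the closed ball of radius $\rho\,\delta(s)$ about $p_s$. These compact convex sets form a locally finite family, and the sets of two adjacent vertices are nested.

Put $A_H=A_s$ for each hyperplane $H$ of type $s$. For a cube $c$ of $\Sigma$, let $A_c$ be the intersection of the sets $A_H$ over the hyperplanes that cross $c$, with $A_c=X$ when $c$ is a vertex. Define
\[
U=U(X,\Sigma)=\bigcup_c A_c\times c\ \subset\ X\times\Sigma,
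\]
with the length metric obtained by gluing the product metrics of the pieces. The group $W\rtimes K$ acts on $X$ through its quotient $K$, and its diagonal action preserves $U$.
\end{cons}

\begin{prop}
\label{cat0}
The space $U$ is a proper $\CAT(0)$ space on which $W\rtimes K$ acts geometrically. Each subspace $X\times\{w\}$ is convex and isometric to $X$.
\end{prop}

\begin{proof}
The space $U(Y,\Sigma')$ makes sense for any complete $\CAT(0)$ space $Y$ and any $\CAT(0)$ cube complex $\Sigma'$ whose hyperplanes $H$ are assigned non-empty closed convex sets $A_H\subset Y$, with the sets of crossing hyperplanes nested. If $\Sigma''\subset\Sigma'$ is a convex subcomplex, then the gate map $g\colon\Sigma'\to\Sigma''$ projects each cube $c$ onto a cube crossed only by hyperplanes that cross $c$. Thus $\mathrm{id}\times g$ is a $1$--Lipschitz retraction of $U(Y,\Sigma')$ onto $U(Y,\Sigma'')$, and the latter space is isometrically embedded.

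We prove that $U(Y,\Sigma')$ is complete and $\CAT(0)$ when $\Sigma'$ is finite, by induction on the number of hyperplanes. If there are none, the space is $Y$. Otherwise choose $H$ with $A_H$ maximal under inclusion. Then $A_{H'}\subset A_H$ for each $H'$ that crosses $H$. The carrier of $H$ is $H\times[0,1]$. Removing $H\times(0,1)$ leaves two convex subcomplexes $\Sigma_0$ and $\Sigma_1$, where $\Sigma_i$ contains $H_i=H\times\{i\}$. Therefore
\[
U(Y,\Sigma')=U(Y,\Sigma_0)\ \cup\ \bigl(U(A_H,H)\times[0,1]\bigr)\ \cup\ U(Y,\Sigma_1),
\]
glued along the subspaces $U(A_H,H_i)$. The three pieces are complete and $\CAT(0)$ by induction. The nearest point projection $Y\to A_H$ fixes each $A_{H'}$ with $H'$ crossing $H$, so it induces a $1$--Lipschitz retraction of $U(Y,H_i)$ onto $U(A_H,H_i)$. Hence $U(A_H,H_i)$ is isometrically embedded in $U(Y,\Sigma_i)$, and so it is closed and convex. Theorem~\ref{bh}(1) completes the induction.

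The complex $\Sigma$ is an increasing union of finite convex subcomplexes. Thus $U$ is an increasing union of isometrically embedded $\CAT(0)$ spaces, and so it is $\CAT(0)$. Taking $\Sigma''=\{w\}$ gives the last statement.

The pieces $A_c\times c$ form a locally finite family, because $L$ and the family $(A_s)$ are locally finite. They lie in finitely many orbits. A piece with $\dim c>0$ is compact and has finite stabilizer, and the stabilizer of a piece $X\times\{w\}$ is a conjugate of $K$ acting geometrically on it. Hence $U$ is locally compact and the action is proper and cocompact. It follows that $U$ is complete, and therefore proper.
\end{proof}

\subsection{The cohomology ring of the boundary}

We describe $\partial U$ as an inverse limit in which each step resembles a connected sum. For finitely generated Coxeter groups this description goes back to Davis \cite{Davis83}; see also Fischer \cite{Fischer}.

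Let $C$ and $C^T$ be the preimages of $D$ and $D^T$ under the projection $U\to\Sigma$. We call the translates of $C$ \emph{chambers} and the preimages of hyperplanes \emph{walls}. Fix a base point $o\in X\times\{1\}$.

The chamber $C$ lies in a bounded neighborhood of $X\times\{1\}$, so its closure in $\bar U$ is $C\cup\partial X$. Different chambers have disjoint limit sets. Indeed, if $w\neq w'$, then all paths from $X\times\{w\}$ to $X\times\{w'\}$ cross a certain wall, and this wall has bounded image under the $1$--Lipschitz projection $U\to X$. Put
\[
V_k=\bigcup_{i\leq k}w_iC,\qquad V_k^\circ=U-\bigcup_{i>k}w_iC,\qquad Z_k=\bar{V_k}-V_k^\circ ,
\]
where the closure is taken in $\bar U$. The sets $V_k^\circ$ are open and exhaust $U$, and each $Z_k$ is compact. In particular $Z_0=C^S\cup\partial X$.

\begin{lem}
\label{limit}
For each $p\in\bar U-V_k^\circ$, the geodesic $[o,p]$, including its endpoint, contains a unique point $\pi_k(p)$ of $Z_k$. The maps $\pi_k$ are continuous, and they identify $\partial U$ with the inverse limit of the spaces $Z_k$.
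\end{lem}

\begin{proof}
A wall is the fixed set of an isometry, so it is convex. It has a neighborhood that is locally its metric product with an interval, and it does not contain $o$. Hence a geodesic from $o$ meets a wall at most once, and crosses it there unless it ends there.

Suppose that $p\in wC$ comes strictly before $p'\in w'C$ on a geodesic from $o$. A wall that separates $1$ from $w$ meets $[o,p]$. It therefore strictly separates $o$ from $p'$, and so it separates $1$ from $w'$. Thus $w\preceq w'$. Consequently, if $p'\in V_k$, then all earlier points lie in $V_k^\circ$. Taking limits, we see that a ray from $o$ to an ideal point of $\bar{V_k}$ stays in $V_k$, and hence in $V_k^\circ$. This proves the first statement.

The map $\pi_k$ has closed graph and compact target, so it is continuous. A point of the inverse limit is a sequence of points $z_k\in Z_k$ with $z_k\in[o,z_{k+1}]$. Since the sets $V_k^\circ$ exhaust $U$, these geodesics fit together into a unique ray. So the map from $\partial U$ to the inverse limit is a continuous bijection of compact Hausdorff spaces.
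\end{proof}

The projection $C^S\to D^S\cong L$ is a proper surjection with compact convex fibers, so it is $q$--acyclic for every $q$. Let $f\colon C^S\to F$ be its composition with $L\to F$. The map $jf$ is at bounded distance from the projection $C^S\to X$, since both are equivariant and $K$ acts cocompactly on $C^S$. Therefore $f$ extends to a continuous map $\bar f\colon Z_0\to\bar F$ that is the identity on $\partial X$.

\begin{prop}
\label{sum}
For every $\varphi\colon\partial U\to\TT$ there are maps $\psi_k\colon\bar F\to\TT$ and an isomorphism of graded algebras
\[
\bigoplus_{k\geq0}R(\bar F,\psi_k)\longrightarrow R(\partial U,\varphi)
\]
whose restriction to each summand is controlled. If $\varphi=\psi\bar f\pi_0$ for a map $\psi\colon\bar F\to\TT$, then we may take $\psi_0=\psi$.
\end{prop}

Here different summands have product zero, and the control constant may depend on $k$.

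\begin{proof}
Step 1: the space $Z_0$. Compare the long exact sequences of $(Z_0,\partial X)$ and $(\bar F,\partial X)$. By Theorem~\ref{vb}, Lemma~\ref{LF} and the five lemma, $\bar f$ induces an isomorphism on $H^1(-;\Z)$. So every map $\chi\colon Z_0\to\TT$ is homotopic to $\psi\bar f$ for some $\psi$. The same comparison for the infinite cyclic covers shows that the controlled homomorphism $\bar f^*\colon R(\bar F,\psi)\to R(Z_0,\chi)$ is an isomorphism.

Step 2: adding one chamber. Let $k\geq1$, $w=w_k$ and $\sigma=\sigma(w)$. Put $B=wC^\sigma$ and $E=w(C^\sigma\cap C^{S-\sigma})$. By Lemma~\ref{shelling} and Theorem~\ref{vb}, $B$ has the integral cohomology of a point and $E$ has that of a $(d-1)$--sphere. Lemma~\ref{shelling} also shows that $B=Z_{k-1}\cap wZ_0$, and that $Z_k$ is the union of the closed sets
\[
Z_k\cap\bar{V_{k-1}}=(Z_{k-1}-B)\cup E\qquad\text{and}\qquad Z_k\cap\bar{wC}=(wZ_0-B)\cup E,
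\]
which meet in $E$. Put $Y=Z_{k-1}/B$ and $Y'=wZ_0/B$. Since $d-1>r$, the quotient maps
\[
q\colon Z_k\to Z_k/E=Y\vee Y',\qquad q_1\colon Z_{k-1}\to Y,\qquad q_2\colon Z_0\cong wZ_0\to Y'
\]
are all $r$--acyclic.

Let $\varphi_k\colon Z_k\to\TT$ be any map. It is homotopic to $\eta q$ for some $\eta\colon Y\vee Y'\to\TT$. The preimage of the wedge point in the cover is closed and discrete, and deleting it from an open set does not change cohomology with compact supports in degrees at least two. Hence
\[
R(Y\vee Y',\eta)=R(Y,\eta)\oplus R(Y',\eta),
\]
and the inclusions of the summands are controlled. Put $\varphi_{k-1}=\eta q_1$ and $\chi_k=\eta q_2$. Lemma~\ref{control} gives an isomorphism
\begin{equation}
\label{step}
R(Z_{k-1},\varphi_{k-1})\oplus R(Z_0,\chi_k)\longrightarrow R(Z_k,\varphi_k)
\end{equation}
that is controlled on both summands.

Now suppose that $\varphi_{k-1}$ is given in advance and that $\varphi_k=\varphi_{k-1}\pi_{k-1}$. We claim that \eqref{step} can be chosen to equal $\pi_{k-1}^*$ on the first summand. The map $\pi_{k-1}\colon Z_k\to Z_{k-1}$ is the identity on the first closed set above. It sends the second into $B$, because a geodesic from $o$ to a point of $\bar{wC}$ stays in $V_k$, and so it leaves $V_{k-1}^\circ$ at a point of $wC$. Thus $q_1\pi_{k-1}=cq$, where $c\colon Y\vee Y'\to Y$ collapses $Y'$. Write $\varphi_{k-1}=\eta_1q_1+u$ with $u$ real-valued, and take $\eta=\eta_1c$. Then $\varphi_k=\eta q+u\pi_{k-1}$. With these choices in Lemma~\ref{control} we have $\pi_{k-1}^*q_1^*=q^*c^*$. Since $c^*$ is the inclusion of the first summand, the claim follows.

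Step 3: the limit. By Lemma~\ref{limit} and continuity, $\varphi$ is homotopic to $\varphi_n\pi_n$ for some $n$ and some $\varphi_n\colon Z_n\to\TT$. By Lemma~\ref{control} we may assume that $\varphi=\varphi_n\pi_n$. For $k>n$ let $\varphi_k$ be the restriction of $\varphi_n\pi_n$ to $Z_k$. Continuity, applied to the one-point compactifications of the covers, shows that $R(\partial U,\varphi)$ is the direct limit of the algebras $R(Z_k,\varphi_k)$. The maps to the limit are controlled. Apply \eqref{step} for $k=n,n-1,\dots,1$, apply the claim for all $k>n$, and apply Step 1 to each resulting summand. This gives the required isomorphism. For the last statement take $n=0$.
\end{proof}

From now on we regard the classes $\alpha_x$ of Lemma~\ref{ringF} as elements of $R(\partial U,\varphi)$. They are indexed by the vertices of the labelled graph $\bigsqcup_k\Gamma^{\psi_k}$.

\begin{cor}
\label{graph}
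Let $U$ and $U'$ be constructed from two spaces $X$ and $X'$, using the same $K$, $F$ and $L$. Every isomorphism of graded algebras $R(\partial U',\varphi')\to R(\partial U,\varphi)$ sends each class $\alpha_x$ to a non-zero multiple of a class $\alpha_y$. The map $x\mapsto y$ is a label-preserving isomorphism of graphs.
\end{cor}

\begin{proof}
Let $m$ be a label, and let $\alpha=\sum c_x\alpha_x$ have degree $m$. Vertices with the same label are not adjacent. By Lemma~\ref{ringF} and Proposition~\ref{sum}, multiplication by $\alpha$ therefore maps the part of degree $m$ onto the span of the independent classes $\alpha_x^2$ with $c_x\neq0$. So this linear map has rank one exactly when $\alpha$ is a non-zero multiple of some $\alpha_x$. Adjacency is detected by Lemma~\ref{ringF}(3).
\end{proof}

\begin{rem}
\label{shadow}
If $\varphi=0$, then all maps to $\TT$ and all functions $u$ in the proof of Proposition~\ref{sum} can be taken to be zero. In this case the cover of $\partial U$ is $\partial U\times\Z$, and $\Gamma^{\psi_k}=\Gamma\times\Z$. Fix $k$ and $i$. For all but finitely many vertices $x$ of $\Gamma$, the set $w_kf^{-1}(O_x)$ misses the compact set $B$ of Step 2 (take $B=\emptyset$ if $k=0$). The class $\alpha_{(x,i)}$ of the $k$-th summand is then supported in
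\[
\bigl\{\xi\in\partial U\mid \pi_k(\xi)\in w_kf^{-1}(O_x)\bigr\}\times\{i\}.
\]
The set $f^{-1}(O_x)$ lies within uniformly bounded distance of $(j(x),1)$. Hence, if $j(x)$ converges to $\zeta\in\partial X$, then these supports converge to the point $(w_k\zeta,i)$.
\end{rem}

\section{$\CAT(0)$ groups with many boundaries}
\label{examples}

We now apply Section~\ref{extension} to two groups $K$. For the first, a change of metric makes a ray spiral. For the second, it makes a ray oscillate.

\subsection{A family of twisted flats}

Let $n$ be a large integer, and put $N=8n$, $\omega=e^{2\pi i/N}$ and $\mu=2^{1/n}e^{i\theta}$. Consider the points $z_{h,k}=\omega^h\mu^k$ of $\C$, where $h,k\in\Z$, and the triangles
\[
(z_{h,k},\,z_{h+1,k},\,z_{h,k+1})\qquad\text{and}\qquad(z_{h+1,k},\,z_{h,k+1},\,z_{h+1,k+1}).
\]
If $\theta=\pi/N$ and $n\to\infty$, then their shapes converge to that of the triangle with vertices $0$, $\pi i/4$ and $\log2+\pi i/8$, whose angles are within one degree of $60^\circ$. So we can fix $n\geq10$ and an open interval $I\subset(0,2\pi/N)$ about $\pi/N$ such that, for each $\theta\in I$, these triangles triangulate $\C-\{0\}$ and have all their angles between $50^\circ$ and $70^\circ$. The \emph{$k$-th ring} is the regular $N$--gon with vertices $z_{h,k}$. The triangulation is invariant under multiplication by $\mu^n$, which doubles lengths.

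We now build a complex with one torus for each orbit of triangles. It is a weighted variant of the presentation complexes of Dicks--Leary \cite{DL}.

\begin{cons}
\label{consP}
Step 1: Let $\Delta$ be a triangle between the rings $0$ and $n$. Call $\Delta$ \emph{special} if it has a side on the $n$-th ring. Let $\Lambda_\Delta\subset\C$ be the lattice generated by the side vectors of $\Delta$, together with half of the side on the $n$-th ring if $\Delta$ is special. Put $T_\Delta=\C/\Lambda_\Delta$. The three sides of $\Delta$ determine three simple closed geodesics through $0$ in $T_\Delta$, which we call \emph{circles}. Each circle has the length of its side, except that the circle of a side on the $n$-th ring has half that length. The circles meet only at $0$, with one exception: if $\Delta$ is special, then the circles of the two sides not on the $n$-th ring also cross at their midpoints.

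Step 2: Each $\langle\mu^n\rangle$--orbit of edges now corresponds to two circles of equal length, in two different tori. Identify them isometrically, matching base points and orientations. All base points become one vertex $v$.

Step 3: Let $\Delta$ be as in Step 1, and let $a$ be a vertex of $\Delta$ on the outer of its two rings. For $l\geq0$, map the triangle $\mu^{ln}\Delta$ to $T_\Delta$ by the local isometry
\[
z\longmapsto 2^l(\mu^{-ln}z-a).
\]
Use the same formula for $l=-1$ if $\Delta$ lies between the rings $n-1$ and $n$. These maps do not depend on the choice of $a$. They send all vertices on the rings $k\geq0$ to $v$, and they send each edge with such an endpoint at unit speed along its circle. Hence they agree on common edges, and they define a map on the closed region outside the ring $-1$.

This map sends the vertices of the ring $-1$ to the $N$ crossing points in the special tori. It sends each edge of the ring $-1$ to a segment in a non-special torus that joins the midpoints of two circles and meets the circles nowhere else. Thus it embeds the ring $-1$. Attach along this curve a copy $\Pi$ of the polygon bounded by the ring $-1$.

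Let $P_\theta$ be the resulting piecewise Euclidean complex. The map of Step 3 extends over the polygon to a map $e_\theta\colon\C\to P_\theta$.
\end{cons}

\begin{lem}
\label{npc}
The universal cover $X_\theta$ of $P_\theta$ is $\CAT(0)$, and $e_\theta$ lifts to an isometric embedding $\C\to X_\theta$.
\end{lem}

\begin{proof}
We verify the link condition. Away from $v$ and the $N$ crossing points, a link is a union of arcs of length $\pi$ with common endpoints, so there is nothing to check.

At a crossing point three tori meet, and their links form a chain of three circles of length $2\pi$. The middle circle shares one antipodal pair with the first circle and another antipodal pair with the third. A cycle in this chain is either the middle circle, or it consists of a semicircle and another path between the same antipodal points. So it has length at least $2\pi$. The polygon $\Pi$ adds an arc of some length $\beta$ from a point $p_1$ of the first circle to a point $p_3$ of the third. Let $\beta_1,\beta_2,\beta_3$ be the angles of the three triangles outside the ring $-1$ at the corresponding vertex, so that $\beta_1+\beta_2+\beta_3+\beta=2\pi$. Since these three angles are acute, $\beta_1$ is the distance from $p_1$ to the first antipodal pair, $\beta_2$ is the distance between the two pairs, and $\beta_3$ is the distance from the second pair to $p_3$. Hence every cycle through the new arc has length at least $2\pi$.

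It remains to consider $v$. Let $\Omega$ be the metric graph with a vertex for each $\langle\mu^n\rangle$--orbit of edges, and an edge for each orbit of corners of triangles, whose length is the angle of the corner. The link of $v$ is a double cover of $\Omega$. The three corners of a triangle form a cycle of length $\pi$, which we call \emph{triangular}. Its preimage is the link of $v$ in a torus, so it does not lift to a closed path.

We claim that every other embedded cycle $\gamma$ in $\Omega$ has length at least $2\pi$. Otherwise $\gamma$ has at most seven edges, so it comes from a cycle of corners in $\C-\{0\}$. Draw that cycle as a simple closed polygon through midpoints of edges. If it uses two corners of one triangle, replace them by the third. This shortens the cycle, because the triangle is acute, and the new cycle is again embedded and not triangular. So we may assume that the polygon passes through each triangle at most once, and hence crosses each edge that it meets. At a point of the polygon, take the unit vector that points out of the polygon along the line joining this point to the vertex of the current corner. This is a continuous vector field transverse to a simple closed polygon, so its total rotation is $\pm2\pi$. Along each side it rotates by plus or minus the angle of the corner. Thus the angles add up to at least $2\pi$, which proves the claim.

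An embedded cycle in the link of $v$ projects to a closed path in $\Omega$ without backtracking. If this path is embedded, it is not triangular, so its length is at least $2\pi$. Otherwise it splits at a repeated vertex into two closed paths without backtracking. Each contains an embedded cycle and so has length at least $\pi$. This completes the verification of the link condition.

The map $e_\theta$ sends triangles with a common edge to different tori, and it embeds $\Pi$. So it maps the link of each point of $\C$ locally injectively to a link in $P_\theta$. The image is then a shortest cycle, which is isometrically embedded. Thus $e_\theta$ is a local isometric embedding, and Theorem~\ref{bh}(2) applies.
\end{proof}

For different values of $\theta$, the complexes $P_\theta$ are identified by homeomorphisms that are affine on each torus and on $\Pi$. Let $K$ be their common fundamental group, which is torsion-free. Consider the rose with one petal for each circle of $P_\theta$, and subdivide each petal into three edges. Let $\Gamma$ be the cover of this rose pulled back from $X_\theta\to P_\theta$, with its natural map $j_\theta\colon\Gamma\to X_\theta$. The graph $\Gamma$ does not depend on $\theta$, the quotient $\Gamma/K$ is simplicial, and the Standing Assumptions hold in case (a). We identify $\C$ with its image in $X_\theta$, using lifts that send $z_{0,0}$ to a fixed vertex. The image of $j_\theta$ misses the point $0\in\C$, which lies in the interior of a lift of $\Pi$.

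\begin{lem}
\label{spiral}
For each $\theta\in I$ there is an embedded edge ray $\gamma$ in $\Gamma$ such that:
\begin{enumerate}
\item $j_\theta\gamma$ tends to infinity inside the sector $0\leq\arg z\leq2\pi/N$ of $\C\subset X_\theta$;
\item for each $\theta'\in I-\{\theta\}$, the path $j_{\theta'}\gamma$ tends to infinity in $\C\subset X_{\theta'}$, and a continuous branch of its argument tends to $+\infty$ or $-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For $k\geq0$ put $h_k=-\lfloor k\theta N/2\pi\rfloor$. Then $h_{k+1}$ is $h_k$ or $h_k-1$, so the points $z_{h_k,k}$ are the consecutive vertices of an edge path in the triangulation. Its edge between the rings $k$ and $k+1$ is wrapped $2^{\lfloor k/n\rfloor}$ times around a circle, whatever the value of the parameter. So the path determines an embedded edge ray $\gamma$ in $\Gamma$. For the parameter $\theta'$, the argument of $z_{h_k,k}$ along the path is $2\pi h_k/N+k\theta'$. This number lies in $[0,2\pi/N)+k(\theta'-\theta)$, and both statements follow.
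\end{proof}

\subsection{Boundaries that are not cell-like equivalent}
\label{proofmain}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Section~\ref{extension} to the group $K$ and the graph $\Gamma$ above. By Proposition~\ref{cat0}, the group $W\rtimes K$ acts geometrically on each space $U_\theta=U(X_\theta,\Sigma)$. Let $G$ be the kernel of the homomorphism $W\rtimes K\to(\Z/2)^{d+1}$ that kills $K$ and sends $s\in S$ to the basis vector numbered $\delta(s)$. Since $K$ is torsion-free, an element of finite order lies in $W$. It is therefore conjugate into $\langle\sigma\rangle$ for some simplex $\sigma$, and the homomorphism is injective on $\langle\sigma\rangle$. So $G$ is torsion-free. It has finite index, which proves (1).

Let $\theta\neq\theta'$, and suppose that $\partial U_\theta$ and $\partial U_{\theta'}$ are cell-like equivalent. Write $\bar F_\theta$ and $\bar F_{\theta'}$ for the two compactifications of $F$. Let $x_0,x_1,\dots$ be the vertices of the ray that Lemma~\ref{spiral} associates to $\theta$.

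The space of directions of $X_{\theta'}$ at $0\in\C$ is a circle. Sending a point to the initial direction of the geodesic from $0$ defines a continuous map $\bar X_{\theta'}-\{0\}\to\TT$, which equals $\arg(z)/2\pi$ on $\C-\{0\}$. Its composition with $j_{\theta'}$ extends to a map $\psi'\colon\bar F_{\theta'}\to\TT$. Put $\varphi'=\psi'\bar f\pi_0$, and decompose $R(\partial U_{\theta'},\varphi')$ as in Proposition~\ref{sum}, with first summand $R(\bar F_{\theta'},\psi')$.

Lift our ray to a ray $(x_i')$ in $\Gamma^{\psi'}$. By Lemma~\ref{spiral}(2), the heights $t_i$ of the vertices $x_i'$ tend to $+\infty$ or $-\infty$. The sets $j_{\theta'}(O_{x_i})$ have bounded diameter and tend to infinity, so the diameter of $\psi'(O_{x_i})$ tends to zero. Since $O_{x_i'}$ is connected, the class $\alpha_{x_i'}\in R(\bar F_{\theta'},\psi')$ is supported over $(t_i-1,t_i+1)$ for large $i$.

Proposition~\ref{ce} gives a map $\varphi\colon\partial U_\theta\to\TT$ and a controlled isomorphism
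\[
\Theta\colon R(\partial U_{\theta'},\varphi')\longrightarrow R(\partial U_\theta,\varphi).
\]
Put $\beta_i=\Theta(\alpha_{x_i'})$. Then $\beta_i^2\neq0$, and there is a constant $\kappa$ such that $\beta_i$ is supported over $(t_i-\kappa,t_i+\kappa)$ for large $i$.

We now show that the classes $\beta_i$ are also supported over one bounded interval. Decompose $R(\partial U_\theta,\varphi)$ as in Proposition~\ref{sum}. By Corollary~\ref{graph}, $\beta_i$ is a multiple of a class $\alpha_{y_i}$, where $(y_i)$ is an edge path with the same labels as $(x_i)$. Being connected, this path lies in a single graph $\Gamma^\psi$, where $\psi=\psi_k\colon\bar F_\theta\to\TT$. The labels determine its image in the simplicial graph $\Gamma/K$. Hence its projection to $\Gamma$ is $(gx_i)$ for some $g\in K$.

By Lemma~\ref{spiral}(1), the sets $O_{gx_i}$ accumulate in $\bar F_\theta$ only on an arc of $\partial X_\theta$, namely the boundary of a translate of the sector. The restriction of $\psi$ to this arc lifts to $\R$. So $\psi$ has a bounded lift $\tilde\psi$ on some neighborhood of the arc in $\bar F_\theta$. This neighborhood contains $O_{gx_i}$ for all $i$ beyond some $i_0$. On the connected set $\bigcup_{i\geq i_0}O_{y_i}$, the height differs from $\tilde\psi$ by a constant integer, so the height is bounded there. By Lemma~\ref{ringF}(4) and the control on the $k$-th summand, all the classes $\beta_i$ with $i\geq i_0$ are supported over one bounded interval $J$.

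For large $i$ the intervals $J$ and $(t_i-\kappa,t_i+\kappa)$ are disjoint, and $\beta_i$ is supported over each of them. Hence $\beta_i^2=0$. This contradiction proves (2).
\end{proof}

\subsection{A right-angled Coxeter group with non-homeomorphic boundaries}
\label{proofracg}

In case (b) of the Standing Assumptions, our construction stays inside the class of right-angled Coxeter groups.

\begin{lem}
\label{cox}
In case (b), $W\rtimes K$ is a finitely generated right-angled Coxeter group.
\end{lem}

\begin{proof}
Let $G'$ be the right-angled Coxeter group generated by the generators $t$ of $K$ and the vertices $s$ of $L_0$, with the following commuting pairs: those of $K$, the pairs of adjacent vertices of $L_0$, and the pairs $(s,t)$ with $s\in M_t$. There is an obvious homomorphism $G'\to W\rtimes K$.

Each $K$--orbit of vertices of $L$ meets $L_0$ exactly once. The stabilizer of a vertex $s$ of $L_0$ is $\langle t\rangle$ if $s\in M_t$, and is trivial if $s$ lies in no $M_t$. Therefore $g\cdot s\mapsto gsg^{-1}$ is a well-defined equivariant map $S\to G'$. Every edge of $L$ is a translate of an edge of $L_0$, so this map respects the relations of $W$. Together with the inclusion of $K$, it defines an inverse homomorphism $W\rtimes K\to G'$.
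\end{proof}

\begin{proof}[Proof of Theorem~\ref{racg}]
Let $K$ be the right-angled Coxeter group whose nerve is the suspension of three points $a$, $b$, $c$. This is the simplest of the Seifert type examples in \cite{HNT}. Its Davis complex is $T\times\R$, where $T$ is a trivalent tree with edges labelled $a$, $b$, $c$. For $\lambda>0$ let $X_\lambda$ be this complex with the edges labelled $c$ given length $\lambda$ and all other edges given length one. Let $\Gamma$ be the barycentric subdivision of its $1$--skeleton, and let $j$ be the inclusion. By Proposition~\ref{cat0} and Lemma~\ref{cox}, a single finitely generated right-angled Coxeter group acts geometrically on all the spaces $U_\lambda=U(X_\lambda,\Sigma)$. We prove that their boundaries are pairwise non-homeomorphic.

Let $\lambda\neq\lambda'$. Let $\gamma$ be the geodesic ray in $T$ that starts at the identity and reads the word $(ab)^{n_1}(ac)^{n_2}(ab)^{n_3}\cdots$, where $n_l=l!$. The quadrant $\gamma\times[0,\infty)$ is flat and convex in both $X_\lambda$ and $X_{\lambda'}$. Choose a monotone edge ray $(x_i)$ of $\Gamma$ in this quadrant that starts at the corner and stays within bounded distance of the diagonal for the metric of $X_\lambda$. It converges to a point $\xi\in\partial X_\lambda$. In $X_{\lambda'}$, the slopes at the ends of the successive blocks tend alternately to $1$ and to $(1+\lambda)/(1+\lambda')$. So the ray has at least two accumulation points in $\partial X_{\lambda'}$.

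Suppose that $h\colon\partial U_\lambda\to\partial U_{\lambda'}$ is a homeomorphism. Then $h\times\mathrm{id}_\Z$ induces an isomorphism $R(\partial U_\lambda,0)\to R(\partial U_{\lambda'},0)$. Let $\beta_i$ be the image of the class $\alpha_{(x_i,0)}$ of the first summand. Then $\beta_i^2\neq0$. By Remark~\ref{shadow}, the classes $\beta_i$ are supported in sets that converge to $(h(\xi),0)$.

By Corollary~\ref{graph}, there are $k$, $l$ and an embedded edge ray $(y_i)$ in $\Gamma$, with the same labels as $(x_i)$, such that $\beta_i$ is a multiple of the class $\alpha_{(y_i,l)}$ of the $k$-th summand. The neighbors in $\Gamma$ of a vertex of $T\times\R$ have distinct labels, and the midpoint of an edge has only two neighbors. So an embedded ray is determined by its first vertex and its labels. Hence $y_i=gx_i$ for some $g\in K$ and all $i$.

The ray $(gx_i)$ has at least two accumulation points in $\partial X_{\lambda'}$. Choose one, $\zeta$, with $w_k\zeta\neq h(\xi)$. By Remark~\ref{shadow}, along a subsequence the classes $\beta_i$ are also supported in sets that converge to $(w_k\zeta,l)$. For large $i$ in this subsequence, $\beta_i$ is therefore supported in each of two disjoint open sets. Hence $\beta_i^2=0$, a contradiction.
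\end{proof}

\end{document}
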